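\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\one}{\mathbf{1}}
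\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\hH}{\widehat H}
\newcommand{\tchi}{\tilde\chi}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title{Asymptotic Completeness Below the Three-boson Threshold\\ in the Translation Invariant Massive Nelson Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the translation invariant massive Nelson model in dimension $\nu\ge3$, with a smooth ultraviolet cutoff and at arbitrary coupling strength. In this generality, spectral and scattering theory have so far been confined to energies below the two-boson threshold. We prove asymptotic completeness below the three-boson threshold, where bosons can be produced and the dressed particle can collide repeatedly with different bosons. In the same region we exclude singular continuous spectrum for almost every total momentum. Nothing is assumed about the mass shells: they may be embedded, non-convex or flat, and they may cross or accumulate. The proof combines a positive commutator estimate for subsystems with an estimate showing that a dressed particle which has just emitted a boson is unlikely to hit another one.
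\end{abstract}

\tableofcontents

\section{Introduction and Results}

The massive Nelson model \cite{Ne} describes a quantum particle coupled linearly to a field of massive scalar bosons. For a confined particle, asymptotic completeness was proved by Derezi\'nski and G\'erard \cite{DG}. For a freely moving particle the corresponding question is whether every state breaks up, at large times, into a dressed particle and free bosons. This is much harder. The dispersion relations of the dressed particles, the mass shells, are produced by the interaction, and little is known about them unless the coupling is weak.

At arbitrary coupling the answer is known at energies which allow at most one free boson. M{\o}ller and Rasmussen \cite{MR} proved a Mourre estimate below the two-boson threshold, and Dybalski and M{\o}ller \cite{DM} used it to prove asymptotic completeness there. Both papers discuss what prevents one from going higher. At weak coupling, Duerinckx and Shirley \cite{DS} obtained Mourre estimates above the two-boson threshold, and they list the case of large coupling as an open problem. We also mention the theorem of Fr\"ohlich, Griesemer and Schlein \cite{FGS} on Compton scattering, which concerns a regime where the particle is slower than every boson it interacts with.

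The present paper treats, at arbitrary coupling, the whole region in which two free bosons are allowed. Three difficulties appear there.

\textbf{(A)} There may be mass shells embedded in the continuous spectrum, and they generate thresholds. It is suggested in \cite{MR} that one needs these shells to be analytic. Analyticity has been proved for two-body dispersive systems \cite{EMR}, but to our knowledge not for the Nelson model. We show that a weak form of $C^{1,1}$ regularity holds, and that it suffices for almost every total momentum.

\textbf{(B)} The dressed particle can go back and forth between two bosons. This is a dispersive three-body problem. The Mourre estimates of \cite{De,Ge} and the completeness theorem of \cite{BS} for such systems use structural properties of the kinetic energy that are not available for mass shells. We do not prove a Mourre estimate for the full system. Instead we show directly that repeated collisions are improbable.

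\textbf{(C)} Excited shells may be flat, move against their momentum, cross, or form cones at zero momentum. Subsystems may have threshold eigenvalues and resonances of arbitrarily long lifetime. We cannot exclude any of this, so all estimates must be insensitive to it.

The general scheme, a decomposition into incoming and outgoing states followed by a compactness argument, is that of Enss \cite{En}. The idea that successive collisions in different pairs produce smallness goes back to Faddeev \cite{Fa}; see also \cite{IO}. We take from \cite{MR} the form of the conjugate operators and the use of the virial theorem to extract effective velocities.

The rest of this section contains the model, the results and a sketch of the argument. Section~\ref{S2} supplies a calculus for functions of the fiber Hamiltonians. In Section~\ref{S3} we prove the commutator estimate and show that the exceptional energies are countable. Section~\ref{S4} contains the main estimates, and in Section~\ref{S5} we prove the theorems.

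\subsection{The Hamiltonian and its Thresholds}

Let $\cF$ be the bosonic Fock space over $L^2(\R^\nu_k)$, with number operator $N$ and field operators $\phi(g)=a^*(g)+a(g)$. On $\cH=L^2(\R^\nu_{x_0})\otimes\cF$ we consider the Hamiltonian and the total momentum
\[
\mathbf H=\Omega(-\ri\nabla_{x_0})+\dG(\omega)+\phi(\e^{-\ri k\cdot x_0}g),\qquad
\mathbf P=-\ri\nabla_{x_0}+\dG(k).
\]
The following is assumed throughout.

\begin{condition}\label{Cond}
We have $\nu\ge3$ and $\omega(k)=\sqrt{k^2+m^2}$ with $m>0$. The function $\Omega(p)$ is $p^2/2M$ or $\sqrt{p^2+M^2}$ with $M>0$. The form factor $g$ is a real, rotation invariant Schwartz function.
\end{condition}

There is no restriction on the size of $g$. We write $v=\nabla\omega$. The Lee--Low--Pines transformation diagonalizes $\mathbf P$ and turns $\mathbf H$ into the direct integral of the operators
\[
H(\xi)=\Omega(\xi-\dG(k))+\dG(\omega)+\phi(g),\qquad\xi\in\R^\nu,
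\]
on $\cF$. The $n$-boson threshold is
\[
\Sigma^{(n)}(\xi)=\inf_{k_1,\dots,k_n}\Bigl\{\inf\sigma\bigl(H(\xi-k_1-\dots-k_n)\bigr)+\omega(k_1)+\dots+\omega(k_n)\Bigr\}.
\]
These functions are continuous and strictly increasing in $n$, and
$\sigma_{\rm ess}(H(\xi))=[\Sigma^{(1)}(\xi),\infty)$; see \cite{M1,M2} and \cite[Section~1.1]{MR}. By definition,
\begin{equation}\label{thr}
\Sigma^{(n+1)}(\xi)\le\Sigma^{(n)}(\xi-k)+\omega(k).
\end{equation}

\subsection{Extended Objects and Wave Operators}\label{S12}

Let $\cF_n=L^2(\R^{n\nu};\cF)$, without symmetrization. Let $H_n(\xi)$ act on $\cF_n$ as multiplication by
\[
H(\xi-k_1-\dots-k_n)+\omega(k_1)+\dots+\omega(k_n).
\]
Thus $H_0(\xi)=H(\xi)$ and $H_n(\xi)\ge\Sigma^{(n)}(\xi)$. We regard the annihilation operator as a map $a\colon\cF_n\to\cF_{n+1}$,
\[
(a\varphi)(k_1,\dots,k_{n+1})=a(k_{n+1})\varphi(k_1,\dots,k_n).
\]
With $g_{n+1}\colon\cF_n\to\cF_{n+1}$ denoting multiplication by $g(k_{n+1})$, the pull-through formula reads
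\begin{equation}\label{pull}
aH_n(\xi)=H_{n+1}(\xi)a+g_{n+1}.
\end{equation}

For $h\in C_0^\infty(\R^\nu)$, stationary phase gives
\begin{equation}\label{disp}
\sup_{x}\Bigl|\int\e^{\ri k\cdot x-\ri s\omega(k)}g(k)h(k)\,dk\Bigr|=O(|s|^{-\nu/2}).
\end{equation}
Cook's method therefore yields the asymptotic fields
\[
a^\#_\pm(h)=\lim_{s\to\pm\infty}\e^{\ri s\mathbf H}a^\#(\e^{-\ri s\omega}h)\e^{-\ri s\mathbf H}
\]
on vectors of bounded energy. We recall their standard properties \cite{HK,DG}. They satisfy the canonical commutation relations and transform like free fields under the group generated by $(\mathbf P,\mathbf H)$. In particular $a_\pm(h)$ translates the joint spectral support of a vector by $-(k,\omega(k))$, $k\in\supp h$.

Let $\cH_{\rm bnd}\subset\cH$ be the direct integral of the pure point subspaces of the operators $H(\xi)$. It contains all dressed particle states, isolated or embedded. Its elements are annihilated by all $a_\pm(h)$, see Subsection~\ref{S23}. Hence
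\[
W^\pm\bigl(\psi\otimes a^*(h_1)\cdots a^*(h_n)|0\ra\bigr)=a_\pm^*(h_1)\cdots a_\pm^*(h_n)\psi
\]
defines isometries $W^\pm\colon\cH_{\rm bnd}\otimes\cF\to\cH$. They intertwine $(\mathbf P,\mathbf H)$ with
\[
\mathbf P^{\rm x}=\mathbf P\otimes1+1\otimes\dG(k),\qquad\mathbf H^{\rm x}=\mathbf H\otimes1+1\otimes\dG(\omega).
\]

\subsection{The Results}

Put $\cR=\{(\xi,E)\,|\,E<\Sigma^{(3)}(\xi)\}$.

\begin{theorem}[Asymptotic Completeness]\label{ThmAC}
Assume Condition~\ref{Cond}. The wave operators $W^\pm$ are unitary from
$\one_\cR(\mathbf P^{\rm x},\mathbf H^{\rm x})(\cH_{\rm bnd}\otimes\cF)$ onto $\one_\cR(\mathbf P,\mathbf H)\cH$.
In particular the scattering operator $(W^+)^*W^-$ is unitary on the first of these spaces.
\end{theorem}

\begin{theorem}\label{ThmSC}
Assume Condition~\ref{Cond}. For almost every $\xi\in\R^\nu$,
\[
\sigma_{\rm sc}(H(\xi))\cap\bigl(-\infty,\Sigma^{(3)}(\xi)\bigr)=\emptyset .
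\]
\end{theorem}

\begin{remark}
Theorem~\ref{ThmAC} covers all states of energy less than $\inf\sigma(\mathbf H)+3m$, and it puts no bound on the total momentum. It does not settle completeness at all energies. Above $\Sigma^{(3)}$, the system that remains when two bosons are removed need not be in an isolated eigenstate, and our description of emitted waves no longer applies. We also assume more about $\nu$, $\Omega$, $\omega$ and $g$ than is needed in \cite{MR,DM} below $\Sigma^{(2)}$.
\end{remark}

\subsection{A Geometric Point of View}

We must show that a state without outgoing bosons is bound. Suppose that boson~1 is far from the particle and recedes from it. The rest of the system lies below its own two-boson threshold. As long as the rest stays together, a commutator estimate controls its velocity, and boson~1 keeps receding. Boson~1 can therefore be absorbed only after the rest has emitted a second boson and the particle has recoiled.

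The emitted wave is spherical, however long the emitting state has lived. If the dressed particle moves after the emission, rotation invariance spreads its velocity over circles, or over spheres if $\nu>3$. To hit boson~1, this velocity has to lie close to a given line. Thus only a small part of the wave leads to another collision. If the dressed particle is at rest after the emission, it may well absorb boson~1. We show that in this case boson~2 escapes instead, except at countably many energies.

\section{Regularity and Localization}\label{S2}

\subsection{Localized Families}

Let $\cF^s$, $s\in\R$, be the scale of spaces associated with $1+\dG(\omega)$. Consider operators $G(\eta)$ on $\cF$ depending on finitely many real parameters. We call the family \emph{regular} if it is smooth with values in $\mathcal B(\cF^{-s},\cF^s)$ for every $s$. We call it \emph{localized} if, in addition, $a(k)G(\eta)$ is regular in $(\eta,k)$ and all its derivatives decay rapidly in $k$, locally uniformly in $\eta$.

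Write $x=\ri\nabla_k$. Our conjugate operators are
\[
A=\dG(b_Y),\qquad b_Y=\tfrac12(Y\cdot x+x\cdot Y),\qquad Y\in C_0^\infty(\R^\nu;\R^\nu).
\]
Let $G$ be localized, and let $b$ be $b_Y$ or $1+k^2+x^2$. The inequality $\dG(b)^{2n}\le N^{2n-1}\dG(b^{2n})$ shows that $\dG(b)^nG(\eta)$ is bounded and smooth in $\eta$ for every $n$. In particular $G(\eta)$ is compact, with range in the space of Schwartz vectors
\[
\cS=\bigcap_nD\bigl(\dG(1+k^2+x^2)^n\bigr).
\]

\begin{lemma}\label{Lcalc}
Let $f\in C_0^\infty(\R)$ be real.
\begin{enumerate}
\item[(i)] The family $\e^{-\ri tA}f(H(\eta))\e^{\ri tA}$ is regular in $(t,\eta)$.
\item[(ii)] We have
\begin{equation}\label{rho}
a(k)f(H(\eta))=f\bigl(H(\eta-k)+\omega(k)\bigr)a(k)+\rho_f(\eta,k),
\end{equation}
where $\rho_f$ is regular and all its derivatives decay rapidly in $k$.
\item[(iii)] The family $f(H(\eta))$ is localized on the set where $\Sigma^{(1)}(\eta)>\sup\supp f$. The self-adjoint family
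\[
D_f(\eta)=f(H(\eta))-a^*f(H_1(\eta))a
\]
is localized on the set where $\Sigma^{(2)}(\eta)>\sup\supp f$.
\end{enumerate}
The same holds for $H(\eta)+\lambda$, with $\lambda$ as an additional parameter.
\end{lemma}

\begin{proof}
Conjugation by $\e^{\ri tA}$ replaces $k$ by its image under the flow of $Y$ in the two kinetic terms, and $g$ by a Schwartz function $g^t$. Write the result as $H^t=K^t+\phi(g^t)$. Here $\phi(g^t)$ maps $\cF^s$ to $\cF^{s-1/2}$, and $(K^t+1)^{-1}$ maps $\cF^s$ to $\cF^{s+1}$. Iterate the identity
\[
(H^t-z)^{-1}=(K^t+1)^{-1}\bigl[1+(z+1-\phi(g^t))(H^t-z)^{-1}\bigr]
\]
and use duality and interpolation. This shows that the resolvent maps $\cF^s$ to $\cF^{s+1}$ with norm $O(|\mathrm{Im}\,z|^{-1})$, for bounded $z$ and $t$. The bound is uniform in $\eta$ and under addition of a positive constant to $H^t$. Hence $f(H^t)$ is bounded from $\cF^{-s}$ to $\cF^s$.

Each derivative of $H^t$ in $(t,\eta)$ has finite order in the scale and grows at most polynomially in $\eta$. By the Helffer--Sj\"ostrand formula, $f(H^t)$ is of class $C^n$ in $\mathcal B(\cF^s,\cF^{-s})$ when $s$ is large, depending on $n$. Interpolation gives (i).

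By \eqref{pull}, $\rho_f$ is the Helffer--Sj\"ostrand integral of
\[
-g(k)\bigl(H(\eta-k)+\omega(k)-z\bigr)^{-1}(H(\eta)-z)^{-1}.
\]
Its derivatives thus have finite order and decay rapidly in $k$. If $f_1f=f$, then
\[
\rho_f=f\bigl(H(\eta-k)+\omega(k)\bigr)\rho_{f_1}+\rho_ff_1(H(\eta)),
\]
and (ii) follows from (i).

Below $\Sigma^{(1)}(\eta)$ the first term on the right of \eqref{rho} vanishes. This proves the first claim in (iii). The commutation relations give
\[
a(k)D_f(\eta)=\rho_f(\eta,k)-\int a^*(k')\Bigl[a(k)f\bigl(H(\eta-k')+\omega(k')\bigr)\Bigr]a(k')\,dk'.
\]
The integral extends over a compact set, and by \eqref{thr} the first claim applies to the bracket.
\end{proof}

Note that \eqref{rho} implies $f(H(\eta))\cS\subset\cS$, and that $f(H(\eta))G(\eta)$ is localized if $G$ is.

\subsection{Isolated Mass Shells}

\begin{lemma}\label{Lbands}
Let $r_0\in\R$, and let $e_0<\Sigma^{(1)}(r_0\Theta)$ be an eigenvalue of $H(r_0\Theta)$, $\Theta\in S^{\nu-1}$. For $r$ near $r_0$, the part of $H(r\Theta)$ near $e_0$ is a finite sum $\sum_\alpha S_\alpha(r)\Pi_\alpha(r,\Theta)$. The $S_\alpha$ are distinct real analytic functions, and the $\Pi_\alpha$ are localized families of mutually orthogonal projections.
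\end{lemma}

\begin{proof}
For fixed $\Theta$, the map $r\mapsto H(r\Theta)$ is analytic of type (A). The $S_\alpha$ and $\Pi_\alpha$ therefore exist and are analytic in $r$ \cite[Chapter~VII]{Ka}. For suitable $f$ we have $\Pi_\alpha=f(H)\Pi_\alpha f(H)$, so $\Pi_\alpha$ is localized as a family in $r$. Finally, $\Pi_\alpha(r,O\Theta)=\Gamma(O)\Pi_\alpha(r,\Theta)\Gamma(O)^*$ for rotations $O$, and rotations act smoothly on $\cS$.
\end{proof}

We call the pairs $(S_\alpha,\Pi_\alpha)$ \emph{bands}. Countably many bands describe all the isolated spectrum. As functions of $p=r\Theta$ they may be singular at $p=0$.

\subsection{Asymptotic Fields at Fixed Total Momentum}\label{S23}

\begin{lemma}\label{Lasym}
For almost every $\xi$ the following holds. For every $\psi\in\cF$ of bounded energy, the weak limit
\[
a_+\psi=\mathop{\text{\rm w-lim}}_{s\to\infty}\e^{\ri sH_1(\xi)}a\,\e^{-\ri sH(\xi)}\psi
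\]
exists, and $a_+$ intertwines $H(\xi)$ and $H_1(\xi)$. If $a_+\psi=0$, then also $\e^{\ri sH_2(\xi)}a^2\e^{-\ri sH(\xi)}\psi\to0$ weakly. If $\psi$ lies in the singular subspace of $H(\xi)$, then $a_+\psi=0$.
\end{lemma}

\begin{proof}
Let $h\in C_0^\infty(\R^\nu)$ and $\varphi\in\cS$. By \eqref{pull}, the $s$-derivative of $\e^{\ri sH(\xi)}a^*\e^{-\ri sH_1(\xi)}(h\otimes\varphi)$ has the same norm as
\[
\int g(k)h(k)\e^{-\ri s\omega(k)}\,\e^{-\ri sH(\xi-k)}\varphi\,dk .
\]
This is a convolution in $\xi$. By \eqref{disp} and Plancherel's theorem it is $O(s^{-\nu/2})$ in $L^2_{\rm loc}(d\xi;\cF)$. It is thus integrable in $s$ for almost every $\xi$.

Use a countable total set of vectors $h\otimes\varphi$, and let $C$ be large. For almost every $\xi$, the uniformly bounded operators $(H+C)^{-1}\e^{\ri sH}a^*\e^{-\ri sH_1}$ then converge strongly. Taking adjoints gives $a_+$.

Applying this in the fibers $\xi-k_1$, we see that $(H_1+C)^{-1}\e^{\ri sH_1}a^*\e^{-\ri sH_2}$ converges strongly as well. The vectors $(H_1+C)\e^{\ri sH_1}a\e^{-\ri sH}\psi$ are bounded by \eqref{pull}, and they tend weakly to zero if $a_+\psi=0$. Pairing the two proves the second claim.

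Let $\xi\ne0$. On a sphere $|\xi-k|=r$, the operators $H(\xi-k)$ are unitarily equivalent by rotations, and $\omega(k)$ has an absolutely continuous distribution. Hence $H_1(\xi)$ is absolutely continuous. The last claim follows by intertwining.
\end{proof}

By dominated convergence, a vector $\psi\in\cH$ of bounded energy is annihilated by all $a_+(h)$ if and only if $a_+\psi(\xi)=0$ for almost every $\xi$. In particular this is the case in $\cH_{\rm bnd}$. The same statements hold for $s\to-\infty$.

\section{The Commutator Estimate}\label{S3}

\subsection{Velocities}

The \emph{velocity} of a normalized eigenvector $\varphi$ of $H(\eta)$, with eigenvalue $e$, is $V=\la\varphi,\nabla H(\eta)\varphi\ra$. If $\varphi'$ is an eigenvector at $(\eta',e')$, then
\begin{equation}\label{FH}
(e'-e)\la\varphi',\varphi\ra=\la\varphi',(H(\eta')-H(\eta))\varphi\ra .
\end{equation}
Consequently
\begin{equation}\label{FH2}
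e'-e=V\cdot(\eta'-\eta)+o(|\eta'-\eta|)\qquad\text{as }(\eta',\varphi')\to(\eta,\varphi).
\end{equation}
Taking for $\varphi'$ a rotation of $\varphi$, we see that $V\in\R\eta$ if $\eta\neq0$.

Let $\cW(\eta,e)$ be the closed convex hull of the velocities of the eigenvectors at $(\eta,e)$. It is empty if $e$ is not an eigenvalue. For an isolated eigenvalue and $r\ne0$, the set $\cW(r\Theta,e)$ is the convex hull of the vectors $S_\alpha'(r)\Theta$ with $S_\alpha(r)=e$. For $r=0$ it is a ball containing these vectors.

For $e<\Sigma^{(2)}(\eta)$ we define the \emph{threshold velocities}
\[
\cU(\eta,e)=\bigl\{v(k)\,\big|\,v(k)\in\cW(\eta-k,e-\omega(k))\bigr\}.
\]
By \eqref{thr}, only isolated eigenvalues enter this definition. Let $\cV(\eta,e)$ be the closed convex hull of $\cW(\eta,e)\cup\cU(\eta,e)$. It is compact. It lies in $\R\eta$ if $\eta\ne0$, because $k$ and $\eta-k$ are collinear at a threshold.

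\subsection{The Estimate}

By a \emph{Weyl sequence} at $(\eta,e)$ we mean a sequence of unit vectors whose spectral supports with respect to $H(\eta)$ shrink to $e$. Such a sequence is bounded in every $\cF^s$. Recall that
\[
\ri[H(\eta),A]=\dG(Y\cdot v)-\dG(Y)\cdot\nabla H(\eta)-\phi(\ri b_Yg).
\]

\begin{proposition}\label{PMourre}
Let $e<\Sigma^{(2)}(\eta)$, $u\in\R^\nu$ and $\mu\in\R$. Suppose that $\mu>u\cdot V$ for all $V\in\cU(\eta,e)$. Then there are $Y$ and $c>0$ such that
\[
\mathsf C=\mu-u\cdot\nabla H(\eta)+\ri[H(\eta),A]
\]
satisfies $\liminf\la\varphi_n,\mathsf C\varphi_n\ra\ge c$ for all Weyl sequences tending weakly to zero. If $\mu>u\cdot V$ for all $V\in\cV(\eta,e)$, the conclusion holds for all Weyl sequences.
\end{proposition}

\begin{proof}
\emph{Step I: The vector field.} The pairs $(k,w)$ with $w\in\cW(\eta-k,e-\omega(k))$ form a compact set. We choose $Y$ such that
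\begin{equation}\label{Ycond}
\mu-u\cdot w+Y(k)\cdot(v(k)-w)>0
\end{equation}
on this set. Fix $k$. If $v(k)\in\cW(\eta-k,e-\omega(k))$, the value $Y=-u$ works by assumption. Otherwise a large multiple of a vector separating $v(k)$ from this convex set works. The same value works for nearby $k$. Since \eqref{Ycond} is a convex condition on $Y(k)$, a partition of unity produces $Y$.

\emph{Step II: Weakly null sequences.} We have $a\mathsf C=\mathsf C_1a+\tilde g$, where $\tilde g(k)$ is a scalar Schwartz function and
\[
\mathsf C_1(k)=\mu-u\cdot\nabla H(\eta-k)+Y(k)\cdot\bigl(v(k)-\nabla H(\eta-k)\bigr)+\ri[H(\eta-k),A].
\]
By the virial theorem and \eqref{Ycond}, $\mathsf C_1(k)$ is strictly positive on the eigenspace of $H(\eta-k)$ with eigenvalue $e-\omega(k)$. Near this energy the spectrum is discrete, and $k$ ranges over a compact set. Hence $\mathsf C_1\ge c>0$ on the spectral subspace of $H_1=H_1(\eta)$ for a small open interval $\Delta\ni e$.

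Choose $f,f_1\in C_0^\infty(\Delta)$ with $f=1$ near $e$ and $f_1f=f$. Put $\Phi_n=f(H_1)a\varphi_n$. For large $n$,
\[
\varphi_n=D_f\varphi_n+a^*\Phi_n,\qquad a\varphi_n=\Phi_n+\rho_f\varphi_n .
\]
The operator $D_f$ is compact. So are $f_1(H_1)\tilde g$ and $f_1(H_1)\mathsf C_1\rho_f$ as maps $\cF\to\cF_1$, being continuous, compactly supported functions of $k$ with compact values. If $\varphi_n\to0$ weakly, we obtain
\[
\la\varphi_n,\mathsf C\varphi_n\ra=\la\Phi_n,\mathsf C_1\Phi_n\ra+o(1)\ge c\|\Phi_n\|^2+o(1).
\]
The same computation with $1$ in place of $\mathsf C$ gives $\|\Phi_n\|\to1$.

\emph{Step III: General sequences.} Pass to a subsequence with weak limit $\varphi$, which lies in the eigenspace. By the virial theorem and the second assumption, $\la\varphi,\mathsf C\varphi\ra\ge c\|\varphi\|^2$. The cross terms between $\varphi$ and $\varphi_n-\varphi$ tend to zero, and Step~II applies to $\varphi_n-\varphi$.
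\end{proof}

It is convenient to pass to bounded operators. We write $\hH=\theta(H)$, where $\theta$ is smooth and non-decreasing, equals the identity up to an energy above those under consideration, and is constant near $+\infty$. By Lemma~\ref{Lcalc}, all iterated commutators of $\hH(\eta)$ with $A$ are bounded and smooth in $\eta$. On vectors with spectral support where $\theta$ is the identity, the first derivatives and commutators of $H$ and of $\hH$ have the same expectation values.

\subsection{Structure of the Threshold Set}

Fix a unit vector $\Theta$ and identify $\R\Theta$ with $\R$. A set of triples $(r,e,V)\in\R^3$ is called a \emph{branch} if on it $e$ and $V$ are Lipschitz functions of $r$, and
\[
e'-e=V(r'-r)+o(|r'-r|)\qquad\text{as }r'\to r\text{ within the set}.
\]
The values of $r$ need not fill an interval.

\begin{proposition}\label{Pbranch}
There is a countable set $X\subset\R^2$ such that the triples $(r,e,V)$ with
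\[
e<\Sigma^{(2)}(r\Theta),\qquad (r,e)\notin X,\qquad V\in\cV(r\Theta,e)
\]
all have $r\neq0$ and form a countable union of branches.
\end{proposition}

\begin{proof}
\emph{Step I: Thresholds.} At a threshold we may take the boson momentum $k$ and $p=r-k$ on the axis. If $r=0$ this is achieved by a rotation. Let $e_0=e-\omega(k)$.

There are countably many $(p,e_0)$ for which $p=0$ or two distinct bands cross. The thresholds coming from such a point lie on the graph $e=e_0+\omega(r-p)$, and $V=de/dr$.

For all other thresholds, $V=S'(p)$ for a band $S$, and $k=k(V)$ with $k(V)=mV/\sqrt{1-V^2}$. Then $r$ and $e$ are analytic functions of $p$, and $de/dp=V\,dr/dp$. On each interval of definition, either $(r,e)$ is constant or $dr/dp$ has isolated zeros.

Thus, apart from countably many points $(r,e)$, the thresholds lie on countably many analytic graphs over $r$, with $V=de/dr$. We put the omitted points in $X$. We also include the countably many points $(0,e)$ with $\cV(0,e)\ne\emptyset$.

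\emph{Step II: The velocity is single valued.} Label a threshold velocity by the index of its graph, and the velocity of an eigenvector by that eigenvector. The labels form a separable metric space.

Suppose that uncountably many points $(r,e)\notin X$ carry two labels with different velocities $V_1\ne V_2$. Then one of these points is a limit of others, with convergence of both labels. By \eqref{FH2} and Step~I, $e'-e=V_j(r'-r)+o(|r'-r|)$ along this sequence for both $j$. This forces $(r',e')=(r,e)$ eventually, a contradiction.

After enlarging $X$ we may therefore assume that $\cV(r\Theta,e)$ has at most one element outside $X$. It remains to treat the eigenvalues with $\cU(r\Theta,e)=\emptyset$.

\emph{Step III: Eigenvalues away from thresholds.} Apply Proposition~\ref{PMourre} with $u=0$ and $\mu=0$. Condition \eqref{Ycond} is open in the supremum norm, so we may take $Y$ from a fixed countable set. By the virial theorem the eigenprojection $P$ has finite rank. Weyl sequences orthogonal to its range tend weakly to zero. Hence, with $\hH=\hH(r\Theta)$,
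\begin{equation}\label{strict}
c\|\psi\|^2\le\la\psi,\ri[\hH,A]\psi\ra+C\|(\hH-e)\psi\|^2\qquad\text{if }P\psi=0.
\end{equation}
In particular a Mourre estimate with compact error holds at $e$. If such an estimate holds and the first three commutators with $A$ are bounded, then the eigenvectors lie in $D(A)$ \cite[Theorem~1.4]{CGH}. For $\psi\in D(A)$ we may thus insert $(1-P)\psi$ in \eqref{strict} and undo the commutator. This gives
\begin{equation}\label{Hardy}
\|(1-P)\psi\|\le C\bigl(\|A(\hH-e)\psi\|+\|(\hH-e)\psi\|\bigr).
\end{equation}

Choose a normalized eigenvector $\varphi$ for each $(r,e)$. Divide these points into countably many classes such that in each class $Y$ is fixed, the vectors $\varphi$ are within distance $1/2$ of each other, and $|r|$, $|e|$, $\|A\varphi\|$ and the constant in \eqref{Hardy} are bounded.

For two points of one class, \eqref{FH} gives $|e'-e|\le C|r'-r|$. We have
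\[
(\hH(r\Theta)-e)\varphi'=\bigl(\hH(r\Theta)-\hH(r'\Theta)+e'-e\bigr)\varphi' ,
\]
so \eqref{Hardy} yields $\|\varphi'-P\varphi'\|\le C|r'-r|$. By Step~II the eigenvector $P\varphi'$ has velocity $V$. Therefore $|V'-V|\le C|r'-r|$. Using \eqref{FH} with $P\varphi'$ in place of $\varphi$, we get $e'-e=V(r'-r)+O(|r'-r|^2)$. Each class is thus a branch.
\end{proof}

We now return to the full system. Let $\xi\ne0$ and $E<\Sigma^{(3)}(\xi)$. We abbreviate
\[
\cV_k=\cV(\xi-k,E-\omega(k)),\qquad v_j=v(k_j),\qquad p=\xi-k_1-k_2 .
\]
Let $\cZ$ be the set of triples $(k_1,k_2,w)$ for which there are a band $S$ and a unit vector $\Theta$ with
\[
p=|p|\Theta,\qquad S(|p|)+\omega(k_1)+\omega(k_2)=E,\qquad w=S'(|p|)\Theta .
\]
This set is compact. It describes two free bosons and a dressed particle of velocity $w$. By the definition of threshold velocities,
\begin{equation}\label{slow}
(k_1,k_2,w)\in\cZ\ \text{ and }\ w=v_2\quad\Longrightarrow\quad w\in\cV_{k_1}.
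\end{equation}

\begin{definition}
A momentum $k$ is \emph{leading} if $v(k)$ does not lie in the convex hull of $\cV_k\cup\{0\}$. The energy $E$ is \emph{exceptional} for $\xi$ if
\begin{enumerate}
\item[(a)] $v(k)\in\cV_k$ for some $k$, or
\item[(b)] there is $(k_1,k_2,0)\in\cZ$ such that neither $k_1$ nor $k_2$ is leading.
\end{enumerate}
\end{definition}

\begin{proposition}\label{Pexc}
For almost every $\xi$ there are at most countably many exceptional energies.
\end{proposition}

\begin{proof}
Take $\Theta=\xi/|\xi|$. In case (a), $k$ and $\xi-k$ are collinear, so $k$ lies on the axis. Put $(r,e)=(|\xi|-k,E-\omega(k))$. Each point $(r,e)\in X$ determines $E$. On a branch, (a) reads
\[
|\xi|=r+k(V(r)).
\]
The right-hand side is Lipschitz on each set where $|r|\le n$ and $|V|\le1-1/n$. A Lipschitz function on a bounded subset of $\R$ takes almost every value only finitely often. This settles (a).

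Now let $E$ satisfy (b) but not (a). Suppose $k_2=0$. Then \eqref{slow} gives $0\in\cV_{k_1}$, and since $k_1$ is not leading, (a) would hold. So $k_2\neq0$, and likewise $k_1\ne0$. It follows that
\[
v_j=\lambda_jV_j,\qquad V_j\in\cV_{k_j},\qquad0<\lambda_j<1 .
\]
As before, both $k_j$ lie on the axis. Moreover $E=e_0+\omega(k_1)+\omega(k_2)$, where $e_0$ is one of the countably many critical values of the bands.

Suppose there are uncountably many such $E$. We may assume that $e_0$ is the same for all of them, and that for each $j$ the triples $(|\xi|-k_j,E-\omega(k_j),V_j)$ lie on one branch. Some $(E,k_1,k_2)$ is then a limit of others with different energies. The increments along this sequence satisfy
\[
\Delta E=(v_j-V_j+o(1))\,\Delta k_j\quad(j=1,2),\qquad
\Delta E=\sum_{j=1}^2(v_j+o(1))\,\Delta k_j .
\]
Hence $1=\sum_jv_j/(v_j-V_j)=\sum_j\lambda_j/(\lambda_j-1)<0$, which is absurd.
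\end{proof}

\section{The Escape Estimate}\label{S4}

We fix $\xi\ne0$ for which Lemma~\ref{Lasym} holds, and a non-exceptional energy $E<\Sigma^{(3)}(\xi)$. We write $H=H(\xi)$ and $H_n=H_n(\xi)$. The operator $x_j=\ri\nabla_{k_j}$ is the position of boson $j$ relative to the particle.

The vectors below depend on parameters, among them a \emph{scale} $t\ge1$, and their norms are at most a fixed power of $t$. Constants are independent of the parameters. A quantity is \emph{negligible} if it is $O(t^{-n})$ for all $n$. For a set $Z$ of positions we write $\varphi\prec Z$ if, for all $n$ and $\varepsilon>0$,
\[
\|\one(\dist(x,Z)\ge\rho)\varphi\|\le C_{n,\varepsilon}\,\rho^{-n}\qquad\text{for }\rho\ge\varepsilon t .
\]
The same notation is used with a self-adjoint operator in place of $x$. The relation persists when the scale is increased, and under sums and integrals of polynomial size. For positions, it also persists under multiplication by operator valued functions of the momenta with bounded derivatives.

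\subsection{Charts and Cells}

\begin{lemma}\label{Lminvel}
Let $k^0\in\R^\nu$ and $u\neq0$ satisfy $u\cdot(v(k^0)-V)>0$ for all $V\in\cV_{k^0}$. There are an open ball $U$ centered at $k^0$, an open interval $J\ni E$, a conjugate operator $A$ and $c>0$ with the following property. Put $B=u\cdot x_1+A$. Let $\varphi\in\cF_1$ be supported in $U$, with $\varphi\prec\{B\ge\beta\}$ at scale $t$. Then, for $f\in C_0^\infty(J)$ and $s\ge0$,
\[
\e^{-\ri sH_1}f(H_1)\varphi\prec\{B\ge\beta+cs\}\quad\text{at scale }t+s .
\]
\end{lemma}

\begin{proof}
The commutator $\ri[\hH_1,B]$ is multiplication by a bounded, norm continuous function $\mathsf C(k)$. Apply Proposition~\ref{PMourre} with $\mu=u\cdot v(k^0)$. It gives
\[
\mathsf C(k)\ge3c-C(\hH_1(k)-E)^2
\]
for $k$ in a ball centered at $k^0$. Let $U$ be the concentric ball of one third the radius. Choose $0<\varepsilon<1$ with $4C\varepsilon^2\le c$, and put $J=(E-\varepsilon,E+\varepsilon)$.

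On the tube $U+\R u$, which is invariant under the group generated by $B$, consider $H'=\hH_1+q(u\cdot k)$. Here $q$ is smooth, non-decreasing and constant near $\pm\infty$, and it is chosen as follows, with $C_0=\|\hH_1-E\|+1$. We have $q(u\cdot k)=0$ on $U$, $|q(u\cdot k)|\ge C_0$ at the points of the tube outside the larger ball, and $q'$ is very large wherever $\varepsilon\le|q|\le C_0$.

Fiber by fiber, $\ri[H',B]=\mathsf C+|u|^2q'\ge2c$ on the range of $\one_J(H')$. Indeed, where $|q|\le\varepsilon$ this follows from the bound on $\mathsf C$. Where $\varepsilon\le|q|\le C_0$ it follows from the size of $q'$. Where $|q|\ge C_0$ the range is trivial.

All iterated commutators of $H'$ with $B$ are bounded. Under these hypotheses, \cite[Theorem~1.1]{HSS} states that
\[
\|\one(B\le\beta+cs)\,\e^{-\ri sH'}f(H')\,\one(B\ge\beta)\|\le C_ns^{-n}
\]
for all $n$, uniformly in $\beta$. It follows that
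\[
\|\one(B\le\beta+cs-\rho)\,\e^{-\ri sH'}f(H')\,\one(B\ge\beta-\rho/2)\|\le C_n\rho^{-n}
\]
for $s\ge\sqrt\rho$. For $s\le\sqrt\rho$ the same bound holds, because the $n$-fold commutator of $\e^{-\ri sH'}f(H')$ with $B$ is $O((1+s)^n)$. Finally, $\e^{-\ri sH'}f(H')\varphi=\e^{-\ri sH_1}f(H_1)\varphi$ for $\varphi$ supported in $U$.
\end{proof}

Let $k^0\in\R^\nu$. Consider the vectors $u$ such that $u\cdot(v(k^0)-V)>0$ for all $V\in\cV_{k^0}$, and also for $V=0$ if $k^0$ is leading. Since $E$ is not exceptional, they form a non-empty open set. Choose in it a basis $\fu$ of $\R^\nu$, and choose a ball $U$ for which Lemma~\ref{Lminvel} applies to every $u\in\fu$. We call $(U,\fu)$ a \emph{chart}, and a \emph{leading chart} if $k^0$ is leading.

Consider the following conditions on $(k_1,k_2,w)\in\cZ$ with $k_1\in\overline U$.
\begin{enumerate}
\item[\textbf{(S)}] $u\cdot(v_1-w)>0$ for all $u\in\fu$.
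\item[\textbf{(M)}] $w\ne0$ and $w\ne v_2$.
\item[\textbf{(R)}] The chart is not leading, and there is a leading chart $(U',\fu')$ such that $k_2\in U'$ and $u'\cdot(v_2-w)>0$ for all $u'\in\fu'$.
\end{enumerate}
The letters stand for separating, moving and resting.

If $k_1=k^0$, one of these conditions holds. For $w=v_2$ we have (S), by \eqref{slow}. For $w=0$ we have (S) if $k^0$ is leading. If it is not, then $k_2$ is leading, since $E$ is not exceptional, and we have (R). In all other cases we have (M).

By compactness of $\cZ$ we may shrink $U$ so that one of the conditions holds whenever $k_1\in\overline U$, and so that (S) holds whenever in addition $w=v_2$. We do this first for the leading charts and then for the others. Each of the latter needs only finitely many leading charts in (R). We then keep finitely many charts which cover $\{k\,|\,\inf\sigma(\mathbf H)+\omega(k)\le E+1\}$, together with the leading charts to which they refer.

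Next we decompose the two-boson space. Because bands may be singular at $p=0$, we use a Whitney covering of $\{p\ne0\}$. Let $\delta>0$. A \emph{cell} $\fc$ consists of a dyadic \emph{size} $r\le1$, a ball in $\R^{2\nu}$ of radius $\delta r$ on which $|p|$ is comparable to $r$, and a band $(S,\Pi)$ defined on this ball. On the cell we put
\[
h=S(|p|)+\omega(k_1)+\omega(k_2),\qquad w=S'(|p|)\frac p{|p|},\qquad\text{so that}\quad\nabla_{k_j}h=v_j-w .
\]
Let $J\ni E$ be a small open interval with closure below $\Sigma^{(3)}(\xi)$. By Lemma~\ref{Lbands} there are cells with bounded overlap, on each of which $h$ takes a value in $J$, and cutoffs $\chi_\fc$ supported in the concentric balls of half the radius, such that
\[
\sum_\fc\chi_\fc\Pi_\fc=1\quad\text{on the range of }\one_J(H_2).
\]
We take the family symmetric under $k_1\leftrightarrow k_2$, and we call the image of a cell under this exchange its \emph{mirror}. Let $\tchi_\fc$ be supported in the cell and equal to $1$ on the concentric ball of three quarters the radius. The derivatives of order $n$ of $\chi_\fc$, $\tchi_\fc$, $\Pi_\fc$ and $\nabla h$ are $O(r^{-n})$. A cell \emph{lies over} a chart if $k_1\in U$ throughout the cell.

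\begin{lemma}\label{Lcells}
If $\delta$ and $J$ are small, there is $c>0$ such that the following holds.
\begin{enumerate}
\item[(i)] Every cell lies over some chart. For every chart, and every cell that meets $\{k_1\in U\}$, one of {\rm(S)}, {\rm(M)}, {\rm(R)} holds throughout the cell, with margin $c$.
\item[(ii)] Every cell satisfies one of the following: it is of type {\rm(S)} for a chart over which it lies; its mirror has this property; or $|w|$, $|v_1-w|$ and $|v_2-w|$ are all at least $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $\delta$ and $J$ shrink, the triples $(k_1,k_2,w)$ of any cell lie in an arbitrarily small ball around a point of $\cZ$. The conditions are open and $\cZ$ is compact, so it suffices to check them at points of $\cZ$. For (i) this was done above. For (ii), $w=v_2$ gives (S), $w=v_1$ gives (S) for the mirror, and $w=0$ gives (S) or (R).
\end{proof}

We fix such $\delta$ and $J$, with $J$ so small that Lemma~\ref{Lminvel} applies for all charts. We also fix real $f,f_1\in C_0^\infty(J)$ such that $f_1f=f$ and $f=1$ on an open interval $I\ni E$. From now on $D_f=f(H_1)-a^*f(H_2)a$ acts on $\cF_1$, and similarly for $D_{f_1}$. By Lemma~\ref{Lcalc} these are localized families in $k_1$, and $f(H_2)$ and $f_1(H_2)$ are localized families in $(k_1,k_2)$.

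\subsection{Propagation in a Cell}

A cell is \emph{large at scale} $t$ if $r\ge ct^{-3/4}$. The value of $c>0$ is immaterial, and there are polynomially many such cells. A \emph{packet} in $\fc$ is a vector $\Phi=\Pi_\fc\Phi\in\cF_2$ supported in the concentric ball of half the radius. On packets, $H_2$ acts as multiplication by $h$.

At distance $\rho\ge\varepsilon|s|$ from the set $s\nabla h(\fc)$, the Fourier transform of $\tchi_\fc\Pi_\fc\e^{-\ri sh}$ is $O((r\rho)^{-n})$, by non-stationary phase. Hence, if $\Phi\prec Z$ at scale $t$ and $\fc$ is large at scale $t+|s|$, then
\begin{equation}\label{flow}
\tchi_\fc\Pi_\fc\,\e^{-\ri sh}\Phi\prec Z+s\nabla h(\fc)\quad\text{at scale }t+|s| .
\end{equation}
The same holds with $\chi_\fc$ or $\tchi_\fc f(h)$ in place of $\tchi_\fc$.

Suppose now that $|v_2-w|\ge c$ on the cell, as is the case for types (M) and (R). Since $\delta$ is small, there is a unit vector $e_2$ with $e_2\cdot(v_2-w)\ge c/2$. Let $z\in\R^{\nu-1}$ be the component of $k_2$ orthogonal to $e_2$. Then $(k_1,h,z)$ are coordinates on the cell. We implement this change of variables unitarily and denote the dual variables by $(y,\tau,\zeta)$. Classically,
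\begin{equation}\label{dual}
x_1=y+\tau(v_1-w),\qquad x_2=\tau(v_2-w)+\zeta .
\end{equation}
The group $\e^{-\ri sh}$ translates $\tau$ by $s$ and commutes with $y$ and $\zeta$. Thus $\zeta$ is the impact parameter of boson~2, $\tau$ is the time since it passed the particle, and $y$ is the position of boson~1 at that time.

Let the cell be large, and let $\Phi\prec Z$ be a packet, with $|x_2|\le Ct$ on $Z$. Then in the new variables $\Phi\prec Z'$, where $Z'$ is the set of $(y,\tau,\zeta)$ which \eqref{dual} maps into $Z$ at some point of the cell. This follows from non-stationary phase applied to the kernel of the change of variables, whose phase is $y\cdot k_1+\tau h+\zeta\cdot z-x\cdot k$.

Put $\epsilon=1/(200\nu)$. A packet is \emph{spherical at scale} $T$ if
\[
\|(r\zeta)^\alpha\Phi\|\le C_\alpha T^{C}(rT)^{\epsilon|\alpha|}\quad\text{for all }\alpha,
\]
where $C$ does not depend on $\alpha$. In a large cell this implies $\Phi\prec\{\zeta=0\}$.

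We now introduce the states against which packets will be tested. Write $\Psi_s=\e^{-\ri sH}\Psi$. Fix $\Psi^\sharp\in\cS$ with $f(H)\Psi^\sharp=\Psi^\sharp$, and define
\begin{gather*}
\cK=\{\Psi\,|\,f(H)\Psi=\Psi,\ \|\Psi\|\le1,\ a_+\Psi=0\},\\
\cA_+=\cK\cup\{\Psi^\sharp_{-s}\,|\,s\ge0\},\qquad\cA_-=\{\Psi^\sharp_{s}\,|\,s\ge0\}.
\end{gather*}
The \emph{final time} $s_\Psi$ of $\Psi\in\cA_+$ is $\infty$ if $\Psi\in\cK$, and $s$ if $\Psi=\Psi^\sharp_{-s}$. Up to the final time, $\Psi_s$ stays in $\cA_+$. Constants may depend on $\Psi^\sharp$. We state all estimates for $\cA_+$. The same proofs, with time reversed, give them for $\cA_-$, with $s$, $\tau$ and $u$ replaced by $-s$, $-\tau$ and $-u$.

Call a family of vectors in $\cF_2$ \emph{$j$-smooth} if each of its $k_j$-derivatives is bounded in norm. Such a family satisfies $\sigma\prec\{x_j=0\}$. By the Sobolev inequality in $k_j$, it also satisfies
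\begin{equation}\label{tip}
\|\one(|p|\le Cr)\sigma\|\le Cr^{\nu/2}.
\end{equation}
The vector $a^2\Psi^\sharp$ is both $1$-smooth and $2$-smooth. By \eqref{pull},
\[
(\ri\partial_s-H_2)a^2\Psi_s=\sigma_1(s)+\sigma_2(s),\qquad
\sigma_1=g(k_1)a(k_2)\Psi_s,\quad\sigma_2=g(k_2)a(k_1)\Psi_s ,
\]
and $\sigma_j$ is $j$-smooth. For $\Phi=\Pi_\fc\Phi$ supported in a cell, we obtain
\begin{equation}\label{pair}
\la\Phi,a^2\Psi\ra-\la\e^{-\ri sh}\Phi,a^2\Psi_s\ra=\ri\int_0^s\la\e^{-\ri s'h}\Phi,\sigma_1(s')+\sigma_2(s')\ra\,ds' .
\end{equation}
We say that $\Phi$ \emph{misses $j$} at time $s$ if $\e^{-\ri sh}\Phi$ pairs negligibly, at scale $T+|s|$, with $j$-smooth vectors. Let $s\to s_\Psi$ in \eqref{pair}, using Lemma~\ref{Lasym} if $s_\Psi=\infty$. We find:
\begin{equation}\label{miss}
\text{if $\Phi$ misses $1$ and $2$ for all $s\ge0$, then $\la\Phi,a^2\Psi\ra$ is negligible on $\cA_+$.}
\end{equation}

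\subsection{Suppression of Recollisions}

In this subsection we rescale the cell to unit size. Momenta and $h$ are divided by $r$, and positions and times are multiplied by $r$. All derivatives of $\nabla h$, of $\Pi_\fc$ and of the cutoffs are then bounded, uniformly in the cell.

\begin{lemma}\label{Lthin}
In a cell of type {\rm(M)}, fix $k_1$, the value of $h$, and a unit vector $\hat y$. For $0<\lambda<1$, the set of $z$ with $|\hat y\wedge(v_1-w)|\le\lambda$ has measure at most $C\lambda^{1/4}$.
\end{lemma}

\begin{proof}
The condition says that $w$ is within distance $\lambda$ of the line $v_1+\R\hat y$. Regard $h$ as a function of $p$. It is invariant under rotations about the axis $\R(\xi-k_1)$; if $k_1=\xi$ we take any axis. Rotating our piece of the level surface, we obtain an invariant surface. Its area is bounded, because it lies in a bounded region, $|\nabla_ph|\ge c$ on it, and the second derivatives of $h$ are bounded near it.

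The points within distance $\lambda^{1/4}$ of the axis project to a set of $z$ of measure $O(\lambda^{(\nu-2)/4})$. On the orbit of any other point, $w$ runs uniformly over a $(\nu-2)$-sphere of radius at least $c\lambda^{1/4}$, since $|w|\ge c$. As $\nu\ge3$, the part of this sphere within distance $\lambda$ of a line lies in a slab of width $2\lambda$ in the hyperplane of the sphere. Its relative measure is therefore $O((\lambda/\lambda^{1/4})^{1/2})=O(\lambda^{3/8})$. Integrating over the orbits completes the proof.
\end{proof}

\begin{proposition}\label{Precoll}
There is $\kappa>0$ with the following property. Let $\Phi=\sum_\fc\Phi_\fc$, where the $\Phi_\fc$ are spherical packets in large cells of type {\rm(M)}, at scale $T$, and $\sum_\fc\|\Phi_\fc\|^2\le C$. Suppose that the part of each $\Phi_\fc$ outside
\[
\{cT\le\tau\le CT,\ |y|\ge cT\}
\]
is negligible. Then $|\la\e^{-\ri sH_2}\Phi,a^2\Psi\ra|\le CT^{-\kappa}$ for all $s\ge0$ and $\Psi\in\cA_+$.
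\end{proposition}

\begin{proof}
Consider one rescaled cell and put $L=rT\ge cT^{1/4}$. Up to a negligible error, $\Phi_\fc=\tchi_\fc F$, where $\|F\|\le\|\Phi_\fc\|$ and $F$ is supported, in the dual variables, in
\[
\{cL\le\tau\le CL,\ |\zeta|\le L^{2\epsilon},\ |y|\ge cL\}.
\]
Divide $y$-space into cubes of side $L^{7/10}$, with centers $y_i$. This gives an orthogonal decomposition $F=\sum_iF_i$. Let $\beta\in C_0^\infty((-4,4))$ equal $1$ on $[-1,1]$. With $d=v_1-w$ and $\hat y_i=y_i/|y_i|$, put
\[
\beta_i=\beta\bigl(L^{1/5}|\hat y_i\wedge d|^2\bigr),\qquad
\Phi_\fc'=\sum_i\tchi_\fc(1-\beta_i)F_i,\qquad\Phi_\fc''=\sum_i\tchi_\fc\beta_iF_i .
\]

\emph{Step I: $\Phi''_\fc$ is small.} For fixed $(k_1,h)$, Bernstein's inequality gives
\[
\sup_z\|F_i\|^2\le CL^{2\epsilon(\nu-1)}\int\|F_i\|^2\,dz .
\]
By Lemma~\ref{Lthin}, the set of $z$ with $\beta_i\ne0$ has measure $O(L^{-1/40})$. Hence
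\[
\|\tchi_\fc\beta_iF_i\|^2\le CL^{-1/40+1/100}\|F_i\|^2 .
\]
Each derivative of $\tchi_\fc\beta_i$ costs at most $L^{1/5}$, which is much less than the side of a cube. The terms belonging to non-adjacent cubes are therefore almost orthogonal, with rapid decay in their distance. Schur's test gives
\[
\|\Phi_\fc''\|\le CT^{-\kappa}\|\Phi_\fc\|
\]
for a fixed $\kappa>0$.

\emph{Step II: $\Pi_\fc\Phi'_\fc$ misses $2$.} The same derivative bounds and almost orthogonality give $\Phi'_\fc\prec\{\tau\ge cL\}$. Thus $\e^{-\ri sh}\Phi'_\fc\prec\{\tau\ge cL+s\}$. A $2$-smooth vector is smooth in $h$ on the cell, and so is concentrated at $\tau=0$.

\emph{Step III: $\Pi_\fc\Phi'_\fc$ misses $1$.} In the original coordinates consider the vector field
\[
X_i=\bigl(|d|^2\hat y_i-(d\cdot\hat y_i)\,d\bigr)\cdot\nabla_{k_1}.
\]
It annihilates $h$ and $z$, so it has the same form in the coordinates $(k_1,h,z)$. Write $F_i=\e^{-\ri y_i\cdot k_1}\tilde F_i$. In the latter coordinates, each $k_1$-derivative of $\tilde F_i$ costs $L^{7/10}$. On the support of $1-\beta_i$ we have
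\[
X_i(y_i\cdot k_1)=|y_i|\,|\hat y_i\wedge d|^2\ge|y_i|L^{-1/5}.
\]
Let $\sigma$ be $1$-smooth. We integrate by parts along $X_i$ in
\[
\la\e^{-\ri sh}\tchi_\fc(1-\beta_i)F_i,\Pi_\fc\sigma\ra .
\]
No derivative falls on $\e^{-\ri sh}$, and each step gains a factor $L^{9/10}/|y_i|\le C|y_i|^{-1/10}$. The pairing is therefore $O(|y_i|^{-n})$ for all $n$, uniformly in $s$.

For $s\ge|y_i|^3$ we use the phase $sh$ instead, and integrate by parts along $d\cdot\nabla_{k_1}$ at fixed $k_2$. Here $|d|^2\ge L^{-1/5}$, and each derivative of $F_i$ costs $C|y_i|$. Each step gains $Cs^{-1/2}$, so the pairing is $O(s^{-n})$. Summing over $i$ proves the claim.

By \eqref{miss}, the vectors $\e^{-\ri sh}\Pi_\fc\Phi'_\fc$ with $s\ge0$ pair negligibly with $a^2\Psi$. Since the cells have bounded overlap, Step~I shows that $\sum_\fc\Pi_\fc\Phi_\fc''$ has norm $O(T^{-\kappa})$.
\end{proof}

\subsection{Escape of a Receding Boson}

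\begin{proposition}\label{Pescape}
There are $\varepsilon_0,\kappa>0$ such that the following holds for every chart $(U,\fu)$ and every $u\in\fu$. Put $b=u\cdot x_1$ and let $R\ge1$ be the scale. Let
\[
\varphi^0=D_f\vartheta+a^*\Phi,\qquad\Phi=\sum_\fc\Phi_\fc,\qquad\|\vartheta\|^2+\sum_\fc\|\Phi_\fc\|^2\le C,
\]
where $\vartheta\in\cF_1$ and the $\Phi_\fc$ are packets in large cells. Assume that
\begin{enumerate}
\item[(i)] $\vartheta$ and all $\Phi_\fc$ are supported in $\{k_1\in U\}$ and are $\prec\{b\ge R\}$;
\item[(ii)] unless $\fc$ is of type {\rm(S)}, $\Phi_\fc$ is spherical and $\Phi_\fc\prec\{|x_2|\le\varepsilon_0R\}$.
\end{enumerate}
Then $|\la\varphi^0,a\Psi\ra|\le CR^{-\kappa}$ for all $\Psi\in\cA_+$.
\end{proposition}

\begin{proof}
We run the argument first for the leading charts, where type (R) does not occur, and then for the other charts. The exponent $\kappa$ is decreased finitely many times. Throughout, $t=R+s$ and $t'=R+s'$.

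Fix $\Psi\in\cA_+$. We define the \emph{weight} of a function $\Xi\colon[0,\infty)\to\cF_2$ to be
\[
\sup_{s\le s_\Psi}\Bigl|\int_0^s\la\Xi(s'),\sigma_1(s')\ra\,ds'\Bigr|+\sup_{s\ge0}|\la\Xi(s),a^2\Psi^\sharp\ra| ,
\]
where the suprema are over finite $s$. If $\Xi(s)\prec\{b\ge ct\}$ at scale $t$, the weight is negligible.

\emph{Step I: Fresh packets.} Consider a sum $F$ of packets in cells of type (M) or (R), with bounded square sum of norms. We call $F$ \emph{fresh at scale $T$} if the cells are large, and the packets are spherical and $\prec\{b\ge T,\ |x_2|\le\varepsilon_0T\}$.

Choose $c_1>0$ such that $c_1|u\cdot(v_1-w)|\le1/2$ on all cells, and then choose $\varepsilon_0\ll c_1$. By \eqref{flow},
\begin{equation}\label{fresh}
\begin{aligned}
\e^{-\ri sH_2}F&\prec\{b\ge T/2\}&&\text{for }0\le s\le c_1T,\\
\e^{-\ri sH_2}F&\prec\{|x_2|\ge cs\}&&\text{for }s\ge c_1T .
\end{aligned}
\end{equation}
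We claim that
\begin{equation}\label{fresh2}
|\la\e^{-\ri sH_2}F,a^2\Psi'\ra|\le CT^{-\kappa}\qquad\text{for }s\ge c_1T,\ \Psi'\in\cA_+ .
\end{equation}
In cells of type (M), \eqref{dual} shows that initially $|\tau|\le C\varepsilon_0T$ and $|y|\ge cT$. Proposition~\ref{Precoll} thus applies at time $c_1T$. In cells of type (R) we have $\e^{-\ri sh}F_\fc\prec\{u'\cdot x_2\ge cs\}$. The mirror cell lies over a leading chart and is of type (S) for it. Since $a^2\Psi'$ is symmetric, \eqref{fresh2} follows from the proposition for leading charts.

Now let $\Xi(s)=\one(s\ge s_0)\,\e^{-\ri(s-s_0)H_2}F$ for some $s_0\ge0$. By \eqref{fresh}, the times $s\le s_0+c_1T$ contribute negligibly to the weight, and at later times the pairing with $\sigma_2$ is negligible. By \eqref{pair} and \eqref{fresh2}, the weight of $\Xi$ is therefore $O(T^{-\kappa})$.

\emph{Step II: While the rest stays together, boson 1 recedes.} Put
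\[
\varphi_s=\e^{-\ri sH_1}f(H_1)\varphi^0,\qquad\Phi(s)=\e^{-\ri sH_2}\Phi .
\]
We claim that there is $c>0$ such that, for every localized family $G(k_1)$,
\begin{equation}\label{near}
G^*\varphi_s\prec\{b\ge ct\}\quad\text{at scale }t .
\end{equation}
The adjoint of \eqref{pull} and Duhamel's formula give
\begin{equation}\label{Duh}
\begin{aligned}
\varphi_s={}&f(H_1)a^*\Phi(s)+\e^{-\ri sH_1}f(H_1)D_f\vartheta\\
&-\ri\int_0^s\e^{-\ri(s-s')H_1}f(H_1)\,g_2^*\Phi(s')\,ds' .
\end{aligned}
\end{equation}
If $\Phi(s)$ is integrated over $k_2$ against a smooth kernel, the result is $\prec\{b\ge ct\}$. For cells of type (S) this follows from \eqref{flow}. The remaining part of $\Phi$ is fresh at scale $R$. For $s\le c_1R$ we use the first line of \eqref{fresh}. For later $s$ the result is negligible by the second line, and it is $\prec\{b\ge-Ct\}$ by \eqref{flow}; these two facts imply the assertion.

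The operator $G^*f(H_1)a^*=(af(H_1)G)^*$ is such an integration. This takes care of the first term in \eqref{Duh}. We also obtain $g_2^*\Phi(s')\prec\{b\ge ct'\}$.

Since the $\Pi_\fc$ and $D_f$ are localized, all powers of $A$ are bounded on $g_2^*\Phi(s')$ and on $D_f\vartheta$. These vectors are therefore $\prec\{B\ge ct'\}$ and $\prec\{B\ge R\}$, respectively. By Lemma~\ref{Lminvel}, the last two terms in \eqref{Duh} are $\prec\{B\ge ct\}$. Finally, $A$ commutes with $b=B-A$, the family $G^*$ is smooth in $k_1$, and $\|G^*\one(|A|\ge\rho)\|=O(\rho^{-n})$. This proves \eqref{near}.

\emph{Step III: Reduction to the emitted wave.} Put $\Xi(s)=f_1(H_2)a\varphi_s$. This vector is bounded uniformly in $s$, and
\begin{equation}\label{split}
\varphi_s=D_{f_1}\varphi_s+a^*\Xi(s).
\end{equation}
By \eqref{rho}, $(1-f(H_1))a\Psi$ is smooth in $k_1$. Hence $\la\varphi^0,a\Psi\ra$ differs negligibly from
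\[
\la\varphi_0,a\Psi\ra=\la\varphi_s,a\Psi_s\ra+\ri\int_0^s\la\varphi_{s'},g_1\Psi_{s'}\ra\,ds' .
\]
Let $s\to s_\Psi$. If $s_\Psi=\infty$, the first term on the right tends to zero. Otherwise it becomes $\la\varphi_{s_\Psi},a\Psi^\sharp\ra$. Insert \eqref{split} in the terms that remain. By \eqref{near}, the contributions of $D_{f_1}\varphi_s$ are negligible. As $ag_1\Psi_s=\sigma_1(s)$, it suffices to show that $\Xi$ has weight $O(R^{-\kappa})$.

By \eqref{pull},
\[
(\ri\partial_s-H_2)\Xi(s)=\sigma(s),\qquad\sigma(s)=f_1(H_2)g_2\varphi_s .
\]
The source $\sigma(s)$ is $2$-smooth. It is $\prec\{b\ge ct\}$, by \eqref{near} with $k_2$ as a parameter. By \eqref{rho} and the commutation relations, $\Xi(0)=f(H_2)\Phi+\sigma^0$, where
\[
\sigma^0=f_1(H_2)\rho_f\varphi^0+f(H_2)\Bigl[aD_f\vartheta+\int a^*(k_3)a(k_2)\Phi(k_1,k_3)\,dk_3\Bigr].
\]
Since $D_f$ and the $\Pi_\fc$ are localized, $\sigma^0$ is $2$-smooth and $\prec\{b\ge R\}$. Thus
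\[
\Xi(s)=f(H_2)\Phi(s)+\widetilde\Xi(s),\qquad
\widetilde\Xi(s)=\e^{-\ri sH_2}\sigma^0-\ri\int_0^s\e^{-\ri(s-s')H_2}\sigma(s')\,ds' .
\]
The first term has weight $O(R^{-\kappa})$, by \eqref{flow} for type (S) and by Step~I otherwise. The second term is bounded uniformly in $s$. We decompose it as $\widetilde\Xi=\sum_\fc\Xi_\fc$, with $\Xi_\fc=\chi_\fc\Pi_\fc\widetilde\Xi$.

\emph{Step IV: Small cells.} Put $t_r=r^{-4/3}$, so that $t_rr^{\nu/2}\le r^{1/6}$. Let $r$ be a size with $t_r>R$. In the cells of size $r$, consider the part of $\widetilde\Xi$ produced by $\sigma^0$ and by the sources with $t'\le t_r$.

By \eqref{tip} this part has norm $O(r^{1/6})$ at all times. By \eqref{tip} applied to $\sigma_1$, the times $t\le2t_r$ contribute $O(r^{1/6})$ to its weight. For $t\ge2t_r$ the cells are large and \eqref{flow} applies. In cells of type (S) the part is then $\prec\{b\ge ct\}$. In the other cells it is a free wave which is $\prec\{|x_2|\ge ct\}$, so \eqref{pair} bounds its remaining weight by a multiple of its norm, up to a negligible error. The sum over these $r$ is $O(R^{-1/8})$.

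\emph{Step V: Large cells.} All remaining sources act in cells which are large at the time of emission. In cells of type (S) they produce a vector $\prec\{b\ge ct\}$, by \eqref{flow}. In the other cells, the remaining part of $\sigma^0$ is fresh at scale $R$ and is covered by Step~I.

For the sources $\sigma(s')$ in these other cells, divide the time axis at the points $t=T_i=(1+\varepsilon_1)^iR$, with $\varepsilon_1$ small. Fix a size $r$ and an interval $[T_i,T_{i+1}]\cap[t_r,\infty)$, corresponding to $s_-\le s\le s_+$. During this interval, the wave produced by its sources is $\prec\{b\ge cT_i,\ |x_2|\le C\varepsilon_1T_i\}$, and contributes negligibly. At time $s_+$ this wave equals
\[
F_\fc=\Xi_\fc(s_+)-\e^{-\ri(s_+-s_-)h}\,\Xi_\fc(s_-).
\]
Hence $\sum_\fc\|F_\fc\|^2\le C$. The packets $F_\fc$ are spherical, since the sources are $2$-smooth and $\zeta$ commutes with $h$. For small $\varepsilon_1$ their sum is therefore fresh at scale $cT_i$.

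After time $s_+$ the wave propagates freely, so by Step~I its weight is $O(T_i^{-\kappa})$. For each $i$ there are $O(1+\log T_i)$ sizes. Summing over $r$ and $i$, and decreasing $\kappa$, completes the proof.
\end{proof}

\section{Asymptotic Completeness}\label{S5}

\subsection{Compactness of Orbits}

We keep the notation of Section~\ref{S4}.

\begin{proposition}\label{Pcompact}
If $\psi=\one_I(H)\psi$ and $a_+\psi=0$, then $\{\psi_s\,|\,s\ge0\}$ is precompact in $\cF$.
\end{proposition}

\begin{proof}
We may assume $\|\psi\|\le1$, so that $\psi_s\in\cK$ for all $s$. Call a sequence of operators $(M_i)$ \emph{admissible} if it has the following two properties.
\begin{itemize}
\item $\sum_i\|M_i\Psi\|^2\le C\|\Psi\|^2$ whenever $f(H)\Psi=\Psi$.
\item For each choice of $\Psi^\sharp$ there is a square summable sequence $(\lambda_i)$ such that, for each $i$, the bound $\|M_i\Psi\|\le\lambda_i$ holds either on all of $\cK$ or on all of $\cA_-$.
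\end{itemize}
For an admissible sequence,
\begin{equation}\label{tail}
\lim_{n\to\infty}\ \sup_{s\ge0}\ \sum_{i\ge n}\|M_i\psi_s\|^2=0 .
\end{equation}
For the indices of the first kind this is immediate. For the others, approximate $\psi$ by a vector $\Psi^\sharp\in f_0(H)\cS$ with $f_0\in C_0^\infty(I)$, and apply the first property to $\psi_s-\Psi^\sharp_s$.

\emph{Step I: $D_fa\psi_s$ is precompact.} Let $\chi(k_1)$ belong to a smooth partition of unity subordinate to the charts, and let $(U,\fu)$ be its chart. Since $\fu$ is a basis, each dyadic shell $\{T\le|x_1|<2T\}$ splits into $2\nu$ sets $Z$, on each of which $u\cdot x_1\ge cT$ or $-u\cdot x_1\ge cT$ for some $u\in\fu$.

By duality and Proposition~\ref{Pescape}, $\one_Z(x_1)\chi D_fa\Psi$ is $O(T^{-\kappa})$ on $\cA_+$ or on $\cA_-$, according to the sign. These operators thus form an admissible sequence. Since $\one(|x_1|\le T)\chi D_f$ is compact, \eqref{tail} proves the claim.

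\emph{Step II: Two bosons far away.} Put $F_\fc=\chi_\fc\Pi_\fc f(H_2)a^2$. Take finitely many functions $q\in C_0^\infty(\{1/2<|x|<2\})$ on $\R^{2\nu}$, with small supports, such that $\sum_{T,q}q(x/T)=1$ for $|x|\ge1$, where $T\ge1$ is dyadic.

For each $T$ and $q$, and each size $r\ge T^{-3/4}$, consider $\bigoplus_\fc q(x/T)F_\fc$, the sum being over the cells of size $r$. We split this operator into boundedly many pieces, each of which is $O(T^{-\kappa})$ on $\cK$ or on $\cA_-$. The pieces then form an admissible sequence; the square function bound follows from the bounded overlap of the cells and of the cutoffs $q(x/T)$.

By duality we have to estimate $\sum_\fc\la\Phi_\fc,a^2\Psi\ra$ for
\[
\Phi_\fc=\chi_\fc\Pi_\fc f(h)\,q(x/T)\,G_\fc\prec T\supp q,\qquad\sum_\fc\|G_\fc\|^2\le1 .
\]
By symmetry we may assume $|x_1|\ge1/4$ on $\supp q$. Each basis $\fu$ then contains a vector $u$ such that $u\cdot x_1$ has a fixed sign and is bounded away from zero on $\supp q$. Let $\varepsilon_2>0$ be small. As the supports are small, either $|x_2|\le\varepsilon_2$ or $|x_2|\ge\varepsilon_2/2$ throughout $\supp q$. We say that boson~2 is \emph{near} or \emph{far}, respectively.

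If $\fc$ is of type (S) for a chart over which it lies, Proposition~\ref{Pescape} applies, in the direction of time given by the sign of $u\cdot x_1$. If the mirror has this property and boson~2 is far, we argue in the same way with the bosons exchanged.

In all remaining cases $|v_2-w|\ge c$, by Lemma~\ref{Lcells}(ii). With $\beta$ as before, put
\[
Q=\tchi_\fc\,\beta\bigl(|r\zeta|^2(rT)^{-2\epsilon}\bigr)\,\tchi_\fc .
\]
Write $\Phi_\fc=\Phi^1_\fc+\Phi^2_\fc$ according to $G_\fc=QG_\fc+(1-Q)G_\fc$. The operator $q(x/T)$ is a mollifier of width $1/T\ll r$ in momentum space. By Friedrichs' lemma, its iterated commutators with $r\zeta$ are bounded. This has two consequences.
\begin{itemize}
\item $\Phi^1_\fc$ is spherical.
\item $\Phi^2_\fc$ misses $2$ at all times $s\in\R$. Indeed, for $2$-smooth $\sigma$, all powers of $r\zeta$ are bounded on $\tchi_\fc q(x/T)f(h)\Pi_\fc\chi_\fc\e^{\ri sh}\sigma$, and the error made by inserting $\tchi_\fc$ is negligible. The pairing with $(1-Q)G_\fc$ is thus $O(T^{-n})$. For $|s|\ge CT$ we use \eqref{flow} instead.
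\end{itemize}
If boson~2 is near and $\varepsilon_2$ is small enough, Proposition~\ref{Pescape} applies to $\Phi^1_\fc$, for any chart over which the cell lies. Two cases are left.

(a) \emph{The mirror is of type {\rm(S)} for a chart $(U',\fu')$ over which it lies, and boson~2 is near.} Only $\Phi^2_\fc$ needs to be treated. For a small $c_2>0$ it misses $1$ and $2$ during $0\le s\le c_2T$. If $\varepsilon_2\ll c_2$, then at time $c_2T$ it is $\prec\{u'\cdot x_2\ge cT\}$. We conclude on $\cK$ by \eqref{pair} and Proposition~\ref{Pescape}, with the bosons exchanged.

(b) \emph{We have $|w|,|v_1-w|,|v_2-w|\ge c$.} There is a unit vector $e_1$ with $e_1\cdot(v_1-w)\ge c$ on the cell and $|e_1\cdot x_1|\ge c$ on $\supp q$. Suppose $e_1\cdot x_1<0$; the other case is the time reverse. Then $\Phi^1_\fc$ and $\Phi^2_\fc$ miss $1$ for all $s\le0$. By the time reverse of \eqref{miss}, $\Phi^2_\fc$ contributes negligibly on $\cA_-$.

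It remains to treat $\Phi^1_\fc$ when boson~2 is far. Since $\Phi^1_\fc\prec\{\zeta=0\}$, \eqref{dual} shows that it is concentrated where $cT\le|\tau|\le CT$. The sign of $\tau$ is fixed, because $\supp q$ is small. If $\tau<0$, then $\Phi^1_\fc$ also misses $2$ for $s\le0$, and it contributes negligibly on $\cA_-$. If $\tau>0$, then
\[
e_1\cdot y=e_1\cdot x_1-\tau\,e_1\cdot(v_1-w)\le-cT,
\]
and Proposition~\ref{Precoll} gives the bound on $\cK$.

\emph{Step III: $f(H_2)a^2\psi_s$ is precompact.} Let $F_r=\bigoplus_\fc F_\fc$, summed over the finitely many cells of size $r$. The operator $\tchi_\fc\Pi_\fc\one(|x|\le T)$ is compact. Step~II and \eqref{tail} therefore show that $F_r\psi_s$ is precompact for each $r$. We must show that small $r$ contribute little, uniformly in $s$.

By Lemma~\ref{Lcells}(ii), $|\nabla h|\ge c$ on all cells. By \eqref{flow}, the free evolution over the time $s_r=Ct_r$ moves the region $\{|x|\le2t_r\}$ into its complement, up to an error $O(t_r^{-n})$. By Duhamel's formula and \eqref{tip},
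\begin{equation}\label{shift}
\|F_r\Psi_{s_r}-\e^{-\ri s_rh}F_r\Psi\|\le Cr^{1/6}\|\Psi\|\qquad\text{if }f(H)\Psi=\Psi .
\end{equation}
With $\one_r=\one(|x|>2t_r)$, it follows that
\begin{equation}\label{nearfar}
\|F_r\psi_s\|\le C\|\one_rF_r\psi_s\|+\|\one_rF_r\psi_{s+s_r}\|+Cr^{1/6}.
\end{equation}
The sequence of Step~II remains admissible if each operator belonging to size $r$ is composed with $\e^{-\ri s_rH}$. Indeed, the square function bound survives by \eqref{shift}, and $\cK$ and $\cA_-$ are invariant under the forward evolution. Now \eqref{tail} and \eqref{nearfar} give
\[
\lim_{r_0\to0}\ \sup_{s\ge0}\ \sum_{r\le r_0}\|F_r\psi_s\|^2=0 .
\]
This proves the claim.

\emph{Step IV: Conclusion.} We have
\[
a\psi_s=D_fa\psi_s+a^*f_1(H_2)\,f(H_2)a^2\psi_s+\rho_f\psi_s .
\]
The first two terms are precompact, since $a^*f_1(H_2)$ is bounded. The third is a bounded family of Schwartz functions of $k_1$. Let $\pi_n$ be the projection onto the first $n$ Hermite functions. Then
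\[
\la\psi_s,\dG(1-\pi_n)\psi_s\ra=\|(1-\pi_n)a\psi_s\|^2\to0
\]
as $n\to\infty$, uniformly in $s\ge0$. Since $1-\Gamma(\pi_n)\le\dG(1-\pi_n)$ and $\la\psi_s,N\psi_s\ra$ is bounded, the orbit is precompact.
\end{proof}

\subsection{Proofs of the Main Theorems}

\begin{proof}[Proof of Theorem~\ref{ThmSC}]
Let $\xi\ne0$ be such that Lemma~\ref{Lasym} and Proposition~\ref{Pexc} hold. Let $\psi$ have spectral measure carried by $(-\infty,\Sigma^{(3)}(\xi))$. We claim that
\begin{equation}\label{bound}
a_+\psi=0\quad\Longrightarrow\quad\psi\text{ lies in the pure point subspace of }H(\xi).
\end{equation}
By intertwining, the kernel of $a_+$ is invariant under spectral projections. By Proposition~\ref{Pcompact}, every non-exceptional energy has a neighborhood $I$ such that $\one_I(H(\xi))\psi$ has a precompact forward orbit. By the RAGE theorem this vector has pure point spectral measure. The continuous part of the spectral measure of $\psi$ is thus carried by the countable set of exceptional energies, and so it vanishes. This proves \eqref{bound}.

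By Lemma~\ref{Lasym}, $a_+$ annihilates the singular continuous vectors of bounded energy. The theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmAC}]
The operator $W^+$ is an intertwining isometry, so we only need to show that its range contains $\one_\cR(\mathbf P,\mathbf H)\cH$. Suppose it does not. Then there is a vector $\psi\ne0$ orthogonal to the range, whose joint spectral support is a compact subset of $\cR$.

For $h\in C_0^\infty(\R^\nu)$, the vector $a_+(h)\psi$ is again orthogonal to the range. By \eqref{thr} and $\Sigma^{(2)}\le\Sigma^{(3)}$, its spectral support is again a compact subset of $\cR$. Each application of an operator $a_+(h)$ lowers the maximal energy by at least $m$. After finitely many steps we reach a non-zero vector $\psi'$, with the same two properties, which is annihilated by all $a_+(h)$.

Then $a_+\psi'(\xi)=0$ for almost every $\xi$, and \eqref{bound} gives $\psi'\in\cH_{\rm bnd}$. Thus $\psi'=W^+(\psi'\otimes|0\ra)$ lies in the range of $W^+$, a contradiction. The proof for $W^-$ is obtained by reversing time.
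\end{proof}

\end{document}
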